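\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imaginary}{Im}
\renewcommand{\Re}{\Real}
\renewcommand{\Im}{\Imaginary}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cone}{\mathcal{C}}

\title[Circle patterns with matrix radii]{Circle patterns with matrix radii and a discrete nonabelian Hodge correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study circle patterns on a closed surface whose radii are positive definite matrices, twisted by a representation of the fundamental group in $GL(n,\C)$. Their closing equations are equivalent to a linear matrix inequality. For cone angles less than $2\pi$, we deduce that a pattern exists exactly when the representation is completely reducible, and that it is unique up to automorphisms. Each pattern has a second holonomy. Passing from the first to the second is a diffeomorphism of the irreducible character variety preserving the imaginary part of Goldman's form. On square-tiled Riemann surfaces, the patterns converge under refinement to solutions of Hitchin's equations and, for cone angle $2\pi$, to Narasimhan--Seshadri metrics. At cone angle $2\pi$, Delaunay circle patterns on complex projective surfaces can obstruct existence.
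\end{abstract}

\maketitle

\section{Introduction}

Finding a circle pattern with given combinatorics and angles is a discrete form of uniformization. The radii play the role of a conformal factor, that is, of a Hermitian metric on a line bundle. They exist and are unique by the Koebe--Andreev--Thurston theorem and its descendants \cite{CdV,Rivin,BS04}, and they approximate their smooth counterparts \cite{RS,Schramm}. On a Riemann surface, bundles of higher rank also carry canonical metrics, by the Narasimhan--Seshadri theorem \cite{NS} and the nonabelian Hodge correspondence \cite{Hitchin,Don87,Corlette,Simpson}. We extend the existence, uniqueness and convergence of circle patterns to arbitrary rank.

Take two intersecting Euclidean circles of radii $1/K_i$ and $1/K_j$. Their centers and intersection points span a kite. If its half angles at the centers are $\varphi_{ij},\varphi_{ji}$ and $\Theta_{ij}=\varphi_{ij}+\varphi_{ji}$, then
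\begin{equation}\label{eq:kite}
\cot\varphi_{ij}=\frac{K_i^{-1}K_j+\cos\Theta_{ij}}{\sin\Theta_{ij}} .
\end{equation}
The formula still makes sense for positive definite Hermitian $n\times n$ matrices $K_i,K_j$. Indeed, $K_i^{-1}K_j$ has positive eigenvalues and is self-adjoint for both inner products $K_i$ and $K_j$. So \eqref{eq:kite} defines an operator $\varphi_{ij}$, self-adjoint for both, with spectrum in $(0,\Theta_{ij})$ and with $\varphi_{ij}+\varphi_{ji}=\Theta_{ij}I$.

Throughout, $(V,E,F)$ is a cell decomposition of a closed oriented surface $S_g$ of genus $g>1$, and $(\hat V,\hat E,\hat F)$ is its lift to the universal cover. We denote an edge by its endpoints, although loops and multiple edges are allowed. We write $\ii=\sqrt{-1}$.

\begin{definition}
An angle system assigns a number $\alpha_{ij}>0$ to each oriented edge so that
\[
\Theta_{ij}:=\alpha_{ij}+\alpha_{ji}<\pi,\qquad \Phi_i:=2\sum_j\alpha_{ij}\le 2\pi .
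\]
It is conical if $\Phi_i<2\pi$ for every vertex $i$.
\end{definition}

These are the coherent angle systems of \cite{BS04} with cone angles at most $2\pi$. Every Euclidean circle pattern with such cone angles at the centers provides one.

\begin{definition}
A matrix circle pattern with holonomy $\rho:\pi_1(S_g)\to GL(n,\C)$ is a family of positive definite Hermitian matrices $(K_i)_{i\in\hat V}$ with the following properties. It is equivariant, meaning $\rho_\gamma^*K_{\gamma i}\rho_\gamma=K_i$. At every vertex $i$, with neighbors $1,\dots,r$ in counterclockwise order,
\begin{gather}
e^{2\ii\varphi_{ir}}\cdots e^{2\ii\varphi_{i2}}e^{2\ii\varphi_{i1}}=e^{\ii\Phi_i}I,\label{eq:product}\\
2\sum_{k=1}^r\tr\varphi_{ik}=n\Phi_i.\label{eq:trace}
\end{gather}
\end{definition}

For $n=1$ this says that the kites around $i$ close up with cone angle $\Phi_i$. For $n>1$ the factors in \eqref{eq:product} need not commute. Our first theorem has the same form as the theorem of Corlette and Donaldson on harmonic metrics.

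\begin{theorem}\label{thm:exist}
For a conical angle system, a matrix circle pattern with holonomy $\rho$ exists if and only if $\rho$ is completely reducible. Any two such patterns satisfy $K'_i=B^*K_iB$ for a constant matrix $B$ commuting with $\rho$. In particular, if $\rho$ is irreducible, the pattern is unique up to scale.
\end{theorem}

A pattern has a second holonomy. Put $R_{ij}=e^{2\ii(\varphi_{ij}-\alpha_{ij})}$. Then $R_{ji}=R_{ij}^{-1}$, and \eqref{eq:product} says that $R$ is a flat connection on the dual graph. So there are $G:\hat F\to GL(n,\C)$ and a representation $\rho^\sharp$, unique up to conjugation, with
\begin{equation}\label{eq:frame}
G_{\mathrm{left}(ij)}=R_{ij}\,G_{\mathrm{right}(ij)},\qquad G_{\gamma f}=\rho_\gamma G_f(\rho^\sharp_\gamma)^{-1}.
\end{equation}
We call $\rho^\sharp$ the \emph{dual holonomy}. Let $\mathcal X_n$ be the manifold of conjugacy classes of irreducible representations in $GL(n,\C)$, with Goldman's complex symplectic form $\omega_G$ \cite{Goldman}.

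\begin{theorem}\label{thm:symp}
For a conical angle system, $[\rho]\mapsto[\rho^\sharp]$ is a real analytic diffeomorphism of $\mathcal X_n$ with semialgebraic graph. It preserves the symplectic form $\Im\omega_G$.
\end{theorem}

We next identify the smooth limit. Let $M$ be a Riemann surface of genus $g>1$ glued edge to edge from finitely many unit squares. Cut each square into $N^2$ equal squares, and let $(V,E,F)$ be the dual decomposition, whose vertices are the centers of the small squares. Fix $\theta\in(0,\pi/2]$ and take $\alpha\equiv\theta/2$, so that $\Theta\equiv\theta$ and $\Phi\equiv4\theta$.

On a bundle over $M$ with Hermitian metric $H$, Hitchin's equations for a unitary connection $D$ and an endomorphism-valued $(1,0)$-form $\Psi$ are
\[
F_D+[\Psi,\Psi^\dagger]=0,\qquad \bar\partial_D\Psi=0.
\]
They make $\nabla_\lambda=D+\lambda^{-1}\Psi+\lambda\Psi^\dagger$ flat for all $\lambda\neq0$. Conversely, for fixed $\lambda\ne0$, every irreducible flat connection is of the form $\nabla_\lambda$ for a metric $H$ that is unique up to scale \cite[Theorem 1.1]{Mochizuki}.

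\begin{theorem}\label{thm:conv}
Let $\nabla$ be a flat connection over $M$ with irreducible holonomy $\rho$.
\begin{enumerate}[(a)]
\item Let $\theta<\pi/2$ and $\lambda=\sqrt{\tan(\pi/4-\theta/2)}$, and let $H$ be the metric for which $\nabla=\nabla_\lambda$. As $N\to\infty$, the suitably scaled patterns with holonomy $\rho$ converge uniformly to $H$. Their dual holonomies converge, up to conjugation, to the holonomy of $\nabla_{1/\lambda}$.
\item Let $\theta=\pi/2$, and suppose that the holomorphic bundle underlying $\nabla$ is stable. Let $H$ be its Narasimhan--Seshadri metric, with flat Chern connection $D$, and write $\nabla=D+\Psi$. For large $N$ there is a pattern with holonomy $\rho$, unique up to scale. Suitably scaled, these patterns converge uniformly to $H$. Their dual holonomies converge, up to conjugation, to the holonomy of $D+\Psi^\dagger$.
\end{enumerate}
\end{theorem}

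Thus the map $\nabla_\lambda\mapsto\nabla_{1/\lambda}$ of nonabelian Hodge theory is a pointwise limit of semialgebraic maps that are exactly symplectic.

The proofs rest on convexity. In Section \ref{sec:lmi} we define a closed convex cone $\cone(\rho)$ of equivariant families of positive semidefinite matrices, by one explicit linear matrix inequality per vertex. We call $\rho$ \emph{$\alpha$-stable} if every nonzero element of $\cone(\rho)$ is positive definite at all vertices.

\begin{theorem}\label{thm:cone}
For every angle system and every $\rho$, the cone $\cone(\rho)$ is nonzero, and its positive definite elements are exactly the matrix circle patterns. If $\rho$ is $\alpha$-stable, a pattern exists and is unique up to scale.
\end{theorem}

At cone angle $2\pi$, irreducibility no longer suffices. In the smooth theory, the flat $SL(2,\C)$-bundle of a complex projective structure is unstable as a holomorphic bundle \cite{Gunning}. This has a discrete counterpart. Let $\Theta:E\to(0,\pi)$ be a Delaunay angle structure on a triangulation, so that in particular $\sum_j\Theta_{ij}=2\pi$. As in \cite{Lam}, let $P(\Theta)$ be the space of circle patterns on complex projective surfaces whose circles circumscribe the \emph{faces} and meet at the angles $\Theta$. The angle system $\alpha=t\Theta/2$ is conical for $0<t<1$ and has cone angles $2\pi$ for $t=1$.

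\begin{theorem}\label{thm:oper}
Suppose all vertices have the same even degree $d\ge8$, and $\Theta\equiv2\pi/d$. Let $\rho$ be a lift to $SL(2,\C)$ of the holonomy of any element of $P(\Theta)$. For the angle system $t\Theta/2$, a matrix circle pattern with holonomy $\rho$ exists for $0<t<1$, but not for $t=1$.
\end{theorem}

Section \ref{sec:oper} gives a criterion for such an obstruction for general $\Theta$. We do not prove a converse to Theorem \ref{thm:conv}(b), namely that an unstable bundle has no pattern for large $N$. We also treat convergence only on square-tiled surfaces.

\subsection{Related work}

Our starting point is Lam's paper \cite{Lam}. It uses a cellular cup product to show that $\Im\omega_G$ vanishes on $P(\Theta)$, and we use the same cup product for Theorem \ref{thm:symp}. Smoothness of $P(\Theta)$ was proved by Bonsante--Wolf \cite{BW} for packings and by Schlenker \cite{Schlenker} in general. Li--Xiang \cite{LX} have proposed a proof of the Kojima--Mizushima--Tan conjecture \cite{KMT} for packings with triangular interstices. These works concern ordinary circles. Our results do not depend on them and do not address that conjecture.

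For $n=1$, existence and uniqueness are classical and follow from variational principles \cite{CdV,Rivin,BS04}. For affine tori, Lam \cite{LamTori} identifies the derivative of the rotational holonomy with respect to the scaling holonomy with the discrete harmonic conjugate. The map $\rho\mapsto\rho^\sharp$ is a nonabelian version of that correspondence. The local relation between $K$ and $G$ is a form of the noncommutative Hirota equation of Bobenko--Suris \cite{BS02}. Ward \cite{Ward} gave a different, integrable lattice version of Hitchin's equations in the plane. Convergence of energy-minimizing discrete harmonic maps is studied in \cite{GLM}. We know of no earlier existence or uniqueness theorem for \eqref{eq:product}--\eqref{eq:trace} with $n>1$.

Lemma \ref{lem:polygon} is a matrix version of Hurwitz's proof of the isoperimetric inequality. The comparison of two metrics through $H^{-1}K$ in Section \ref{sec:conv} is modeled on Donaldson's \cite{Don92}.

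\section{Closing equations as a linear matrix inequality}\label{sec:lmi}

We first work at one vertex. Fix an $m$-dimensional Hermitian space, with inner product antilinear in the first argument. Fix $\Phi\in(0,2\pi]$ and self-adjoint operators $\varphi_1,\dots,\varphi_r$ with spectra in $(0,\pi)$. Put
\[
U_0=I,\qquad U_k=e^{2\ii\varphi_k}U_{k-1},\qquad \sigma=2\sum_k\tr\varphi_k .
\]
We say that these data \emph{close} if $U_r=e^{\ii\Phi}I$ and $\sigma=m\Phi$. A \emph{polygon} is a sequence of vectors $v=(v_0,\dots,v_r)$ with $v_r=e^{\ii\Phi}v_0$. Its sides are $\Delta_kv=v_k-v_{k-1}$. If $\Phi<2\pi$, the sides can be prescribed arbitrarily. If $\Phi=2\pi$, they are subject only to $\sum_k\Delta_kv=0$. Define a Hermitian form on polygons by
\[
Q(v)=\sum_{k=1}^r\Big(\langle\Delta_kv,\cot\varphi_k\,\Delta_kv\rangle-2\Im\langle v_{k-1},v_k\rangle\Big).
\]
Suppose $v_k=e^{2\ii\varphi_k}v_{k-1}$. Then $\cot\varphi_k\,\Delta_kv=\ii(v_k+v_{k-1})$, and the $k$-th term of the sesquilinear form $Q(w,v)$ equals
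\begin{equation}\label{eq:telescope}
\ii\langle w_k,v_k\rangle-\ii\langle w_{k-1},v_{k-1}\rangle .
\end{equation}
In particular, the $k$-th term of $Q(v)$ vanishes.

\begin{lemma}\label{lem:polygon}
Let $\nu=m$ if $\Phi<2\pi$, and $\nu=2m$ if $\Phi=2\pi$.
\begin{enumerate}[(a)]
\item If $Q\ge0$, then $\sigma\le m\Phi$, and equality implies that the data close.
\item If the data close, then $Q\ge0$ and $\dim\Ker Q=\nu$. The kernel is spanned by the polygons $(U_ka)_k$ and, when $\Phi=2\pi$, the constant polygons.
\item If $Q$ vanishes on a subspace of dimension $\nu$, then $\sigma\ge m\Phi$, and equality implies that the data close.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\varphi(t)=\varphi_k$ for $k-1<t<k$. On $H^1$ curves $v$ defined on $[0,r]$ with $v(r)=e^{\ii\Phi}v(0)$, consider
\[
\tilde Q(v)=\int_0^r\big(\langle v',\varphi^{-1}v'\rangle-2\Im\langle v,v'\rangle\big)\,dt .
\]
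Work on one unit interval, in an eigendirection of $\varphi_k$ with eigenvalue $\varphi$. The substitution $v=e^{\ii\varphi t}x$ turns the integrand into $(|x'|^2-\varphi^2|x|^2)/\varphi$. As $\varphi<\pi$, the integral is positive definite on functions vanishing at both ends. Its minimum for given end values is
\begin{equation}\label{eq:min}
\frac{\cos\varphi\,(|x_0|^2+|x_1|^2)-2\Re(\bar x_0x_1)}{\sin\varphi}=\cot\varphi\,|v_1-v_0|^2-2\Im(\bar v_0v_1).
\end{equation}
Hence $\tilde Q$ is the orthogonal sum of $Q$ and a positive definite form.

With our boundary condition, the operator $-\frac{\ii}{2}\varphi^{-1}\frac{d}{dt}$ is self-adjoint with compact resolvent for the inner product $\int\langle v,2\varphi w\rangle dt$. Expanding $v$ in orthonormal eigenfunctions, with eigenvalues $\mu$ and coefficients $c_\mu$, gives
\[
\tilde Q(v)=2\sum_\mu\mu(\mu-1)|c_\mu|^2 .
\]
The eigenfunctions solve $v'=2\ii\mu\varphi v$. So the multiplicity of $\mu$ is the multiplicity of $e^{\ii\Phi}$ as an eigenvalue of the unitary operator $U(\mu)=e^{2\ii\mu\varphi_r}\cdots e^{2\ii\mu\varphi_1}$.

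The operator $-\ii U^{-1}dU/d\mu$ is a sum of unitary conjugates of the $2\varphi_k$, hence positive definite. So the eigenvalues of $U(\mu)$ can be written as $e^{\ii\chi_1(\mu)},\dots,e^{\ii\chi_m(\mu)}$ with analytic functions $\chi_a$ satisfying
\[
\chi_a(0)=0,\qquad \chi_a'>0,\qquad \sum_a\chi_a(\mu)=\mu\sigma .
\]
Now $Q\ge0$ if and only if no eigenvalue $\mu$ lies in $(0,1)$. Since $\Phi$ is the least positive element of $\Phi+2\pi\mathbb Z$, this holds if and only if $\chi_a(1)\le\Phi$ for all $a$. This proves (a).

If the data close, each $\chi_a(1)$ is a positive element of $\Phi+2\pi\mathbb Z$, and their sum is $m\Phi$. So all of them equal $\Phi$, and $Q\ge0$. The kernel comes from the eigenvalue $\mu=1$ and, when $\Phi=2\pi$, from $\mu=0$. This proves (b).

Under the hypothesis of (c), at least $\nu$ eigenvalues lie in $[0,1]$, hence at least $m$ in $(0,1]$. Let $p_a$ be the number of elements of $\Phi+2\pi\mathbb Z$ in $(0,\chi_a(1)]$. Then $\sum p_a\ge m$. Also $\chi_a(1)\ge p_a\Phi$, strictly if $p_a=0$. Thus $\sigma\ge m\Phi$, and equality forces $p_a=1$ and $\chi_a(1)=\Phi$ for all $a$.
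\end{proof}

For the angles \eqref{eq:kite} and the inner product $K_i$, the form $Q$ is \emph{linear} in $K$. This motivates the following definition.

\begin{definition}
Let $K$ be an equivariant family of Hermitian matrices. At a vertex $i$ with counterclockwise neighbors $1,\dots,r$, define on polygons in $\C^n$ with $\Phi=\Phi_i$ the form
\[
Q_i(K)(v)=\sum_{k=1}^r\left(\frac{(\Delta_kv)^*(K_k+\cos\Theta_{ik}\,K_i)\,\Delta_kv}{\sin\Theta_{ik}}-2\Im(v_{k-1}^*K_iv_k)\right).
\]
The cone $\cone(\rho)$ consists of the $K$ with $K_i\ge0$ and $Q_i(K)\ge0$ for all $i$.
\end{definition}

For positive definite equivariant $K$, write $\sigma_i=2\sum_j\tr\varphi_{ij}$. Since $\varphi_{ij}+\varphi_{ji}=\Theta_{ij}I$, we always have
\begin{equation}\label{eq:GB}
\sum_{i\in V}(\sigma_i-n\Phi_i)=0 .
\end{equation}

\begin{proposition}\label{prop:lmi}
A positive definite equivariant family is a matrix circle pattern if and only if it lies in $\cone(\rho)$.
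\end{proposition}

\begin{proof}
A pattern lies in the cone by Lemma \ref{lem:polygon}(b). Conversely, on the cone part (a) gives $\sigma_i\le n\Phi_i$ for all $i$. By \eqref{eq:GB} these are equalities, so the data close at every vertex.
\end{proof}

\begin{remark}
The analogue of a circle with center $C$ and radius $K_i^{-1}$ is a set of matrices $C+UK_i^{-1}B$, where $B$ is fixed and $U$ ranges over the unitary group of $K_i$. From $e^{2\ii\varphi_{ij}}=(K_j+e^{-\ii\Theta_{ij}}K_i)^{-1}(K_j+e^{\ii\Theta_{ij}}K_i)$ one obtains
\[
(e^{2\ii\varphi_{ij}}-I)K_i^{-1}=-e^{\ii\Theta_{ij}}(e^{-2\ii\varphi_{ji}}-I)K_j^{-1}.
\]
So neighboring matrix circles can be placed with a common chord, as for $n=1$.
\end{remark}

\section{Existence and uniqueness}

We derive rigidity from the linearity of $Q_i$, and then describe the singular elements of the cone. Together these allow a continuity argument.

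\begin{lemma}\label{lem:rigid}
Let $K$ be a matrix circle pattern with holonomy $\rho$.
\begin{enumerate}[(a)]
\item Every $K'\in\cone(\rho)$ satisfies $\Ker Q_i(K)\subset\Ker Q_i(K')$ for all $i$.
\item Suppose $\rho$ is $\alpha$-stable. Let $L$ be an equivariant Hermitian family such that $Q_i(L)$ vanishes on $\Ker Q_i(K)$ for all $i$. Then $L$ is a real multiple of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:lmi}, $K+K'$ is a pattern. So the space
\[
\Ker Q_i(K+K')=\Ker Q_i(K)\cap\Ker Q_i(K')
\]
has the same dimension as $\Ker Q_i(K)$. This proves (a).

In (b), the form $Q_i(K+tL)$ vanishes on $\Ker Q_i(K)$. By Lemma \ref{lem:polygon}(c) and \eqref{eq:GB}, the family $K+tL$ is a pattern whenever it is positive definite. If $L\neq0$, the interval of such $t$ has a finite endpoint $t_0$. Then $K+t_0L$ lies in $\cone(\rho)$ and is singular at some vertex. By $\alpha$-stability it is zero.
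\end{proof}

\begin{proposition}\label{prop:kernel}
Let $\alpha$ be conical and $K\in\cone(\rho)$. Then $\Ker K_i$ does not depend on $i$, and is therefore $\rho$-invariant. In particular, irreducible representations are $\alpha$-stable.
\end{proposition}

\begin{proof}
Put $W_i=\Ker K_i$, $m_i=n-\dim W_i$ and $m_{ij}=n-\dim(W_i+W_j)$. A semidefinite form $A$ on $\C^n$ induces a form on any quotient $\C^n/W$, namely $A^W(x)=\min_{y\in W}A(x+y)$.

Fix $i$ and give $\C^n/W_i$ the inner product $K_i$. Define $\bar\varphi_{ij}$ on this space by \eqref{eq:kite}, with $K_j^{W_i}$ in place of $K_j$. Its spectrum lies in $(0,\Theta_{ij}]$. Given a polygon in $\C^n/W_i$, lift its $k$-th side to a vector minimizing $K_k$. Since $\Phi_i<2\pi$, the lifts are the sides of a polygon in $\C^n$ that projects to the given one. Hence the form $Q$ of the operators $\bar\varphi_{ij}$ is nonnegative, and Lemma \ref{lem:polygon}(a) gives
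\begin{equation}\label{eq:rank}
\sum_j\tr\bar\varphi_{ij}\le m_i\sum_j\alpha_{ij}.
\end{equation}

Let $W=W_i+W_j$. The kernel of $K_j^{W_i}$ is $W/W_i$, and there $\bar\varphi_{ij}=\Theta_{ij}$. The $K_i$-orthogonal complement of this kernel maps isomorphically onto $\C^n/W$, carrying $K_i$ and $K_j^{W_i}$ to the positive definite forms $K_i^W$ and $K_j^W$. The same holds with $i$ and $j$ exchanged. So the remaining $m_{ij}$ eigenvalues of $\bar\varphi_{ij}$ and $\bar\varphi_{ji}$ add up in pairs to $\Theta_{ij}$, and
\[
\tr\bar\varphi_{ij}+\tr\bar\varphi_{ji}=(m_i+m_j-m_{ij})\Theta_{ij}.
\]
Summing \eqref{eq:rank} over $V$ yields
\[
\sum_{ij\in E}\big(\alpha_{ij}(m_j-m_{ij})+\alpha_{ji}(m_i-m_{ij})\big)\le0 .
\]
All terms are nonnegative. Hence $m_i=m_j=m_{ij}$, that is, $W_i=W_j$ along every edge.
\end{proof}

\begin{proposition}\label{prop:nonzero}
For every angle system and every $\rho$, we have $\cone(\rho)\ne\{0\}$. For conical $\alpha$ and irreducible $\rho$, a pattern exists and depends real analytically on $(\alpha,\rho)$, up to scale.
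\end{proposition}

\begin{proof}
Choose one lift of each vertex and normalize by $\sum\tr K_i=1$. By compactness, $\cone(\rho)\neq\{0\}$ is a closed condition on $(\alpha,\rho)$.

The variety $\Hom(\pi_1(S_g),GL(n,\C))$ is irreducible \cite{RBC}. The irreducible representations form a nonempty Zariski open subset, which is therefore connected and dense. It is smooth \cite{Goldman}. The conical angle systems form a convex set, dense among all angle systems. Let $\mathcal B$ be the product of these two connected sets. It suffices to prove that a pattern exists at every point of $\mathcal B$.

By Propositions \ref{prop:lmi} and \ref{prop:kernel}, the set of such points is closed in $\mathcal B$. It is nonempty: take $\alpha$ constant and small, $\rho$ unitary and irreducible, and $K\equiv I$. We show that it is open.

Near a pattern $K$, define at each vertex the Hermitian matrix
\[
\Lambda_i=-\ii K_i^{1/2}\log\big(e^{-\ii\Phi_i}U_r\big)K_i^{-1/2}.
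\]
By continuity $\tr\Lambda_i=\sigma_i-n\Phi_i$. So the zeros of $\Lambda$ are patterns. By \eqref{eq:GB}, $\Lambda$ takes values in the hyperplane $\sum\tr\Lambda_i=0$, whose dimension $n^2|V|-1$ is one less than the number of unknowns.

Suppose the derivative of $\Lambda$ with respect to $K$ annihilates $L$. Along $K+tL$ we then have $U_r(t)=e^{\ii\Phi_i}I+O(t^2)$. Consider the polygons
\[
v(t)=\big(a,\,U_1(t)a,\dots,U_{r-1}(t)a,\,e^{\ii\Phi_i}a\big).
\]
By \eqref{eq:telescope}, $Q_i(K+tL)(v(t))=O(t^2)$. Since $v(0)\in\Ker Q_i(K)$, differentiation gives $Q_i(L)(v(0))=0$. These $v(0)$ fill the kernel, so $L\in\mathbb RK$ by Lemma \ref{lem:rigid}(b). The derivative is therefore onto the hyperplane. The analytic implicit function theorem gives openness and analytic dependence.
\end{proof}

\begin{lemma}\label{lem:split}
Let $\alpha$ be conical, $K$ a pattern with holonomy $\rho$, and $W$ a $\rho$-invariant subspace. Then every $R_{ij}$ preserves $W$, and $W$ has a $\rho$-invariant complement.
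\end{lemma}

\begin{proof}
The restriction of $K$ to $W$ lies in $\cone(\rho|_W)$, so it is a pattern. Hence each $a\in W$ is the initial point of a $W$-valued polygon on which $Q_i(K)$ vanishes. By Lemma \ref{lem:polygon}(b), this polygon is $(U_ka)_k$. Thus $W$ is preserved by all $U_k$, hence by all $R_{ij}$, and hence by $K_i^{-1}K_j$, which is a M\"obius function of $R_{ij}$. It follows that the $K_i$- and $K_j$-orthogonal complements of $W$ agree. This common complement is $\rho$-invariant by equivariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Combine Propositions \ref{prop:lmi} and \ref{prop:nonzero} with Lemma \ref{lem:rigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Existence follows from Proposition \ref{prop:nonzero} by taking direct sums. The converse is Lemma \ref{lem:split}.

Let $K,K'$ be patterns with holonomy $\rho$. By Lemma \ref{lem:rigid}(a), their forms $Q_i$ have the same kernels. So they have the same operators $U_k$, and $K_i^{-1}K_j=K_i'^{-1}K'_j$ on every edge. Hence $K'_iK_i^{-1}$ is independent of $i$, and so is its adjoint $T=K_i^{-1}K'_i$. By equivariance $T$ commutes with $\rho$. It is positive and self-adjoint for every $K_i$, so $B=T^{1/2}$ satisfies $B^*K_iB=K'_i$.
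\end{proof}

\section{The two pullbacks of $\Im\omega_G$ coincide}

We first show that the construction of $\rho^\sharp$ can be reversed.

\begin{proposition}\label{prop:dual}
Let $K$ be a pattern with holonomy $\rho$. For a face $f$ containing $i$, the matrix $K^\sharp_i=G_f^*K_iG_f$ does not depend on $f$. It defines a pattern on the oppositely oriented surface, with holonomy $\rho^\sharp$ and dual holonomy $\rho$. If $\alpha$ is conical and $\rho$ is irreducible, then $\rho^\sharp$ is irreducible.
\end{proposition}

\begin{proof}
The first claim holds because $R_{ij}$ is $K_i$-unitary. Equivariance follows from \eqref{eq:frame}. The angles of $K^\sharp$ are $G_f^{-1}\varphi_{ij}G_f$ for either face $f$ adjacent to $ij$. So \eqref{eq:trace} is preserved, and
\[
R^\sharp_{ij}=G_{\mathrm{right}(ij)}^{-1}G_{\mathrm{left}(ij)}.
\]
Thus $G^{-1}$ satisfies \eqref{eq:frame} for $R^\sharp$, with left and right exchanged and with $\rho$ and $\rho^\sharp$ exchanged. This gives \eqref{eq:product} for the opposite orientation and identifies the dual holonomy.

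Finally, let $\alpha$ be conical and let $W$ be $\rho^\sharp$-invariant. By Lemma \ref{lem:split}, all $R^\sharp_{ij}$ preserve $W$. So $G_fW$ does not depend on $f$, and it is $\rho$-invariant.
\end{proof}

Goldman's form is the cup product in twisted cohomology composed with the trace \cite{Goldman}, and it can be computed cell by cell as in \cite[Section 5]{Lam}. Suppose a family of flat connections on a cell decomposition of $S_g$ is given by transport matrices along the edges. In a $2$-cell with cyclically ordered corners, let $T_k$ be the transport from corner $0$ to corner $k$. Put $\xi_k=T_k^{-1}dT_k$, a matrix of $1$-forms on the parameter space. Up to a universal sign, the pullback of $\omega_G$ is the sum over all $2$-cells of
\begin{equation}\label{eq:cup}
\frac12\sum_k\tr(\xi_k\wedge\xi_{k+1}).
\end{equation}

\begin{proposition}\label{prop:forms}
On any smooth family of matrix circle patterns with a fixed angle system, the pullbacks of $\Im\omega_G$ by $\rho$ and by $\rho^\sharp$ are equal.
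\end{proposition}

\begin{proof}
Thicken the graph. This decomposes $S_g$ into a polygon for each vertex, a rectangle for each edge and a polygon for each face. The long sides of a rectangle border face polygons, and its short sides border vertex polygons. On the universal cover, $\rho$ is represented by the identity transport along all sides. The representation $\rho^\sharp$ is obtained by using $R_{ij}$ instead along both short sides of the rectangle $ij$, from right to left.

We now change frames, equivariantly and smoothly in the parameters. For an edge $ij$ put $s=K_i^{-1}K_j$. At the two corners of its rectangle near $i$, use one $K_i$-orthonormal frame $b$. At the two corners near $j$, use the $K_j$-orthonormal frame $s^{-1/2}b$. Both long sides then carry the positive definite Hermitian matrix $p=b^{-1}s^{1/2}b$. Both short sides carry a unitary matrix $u$, equal to $I$ for $\rho$ and to $b^{-1}R_{ij}b$ for $\rho^\sharp$. In either case $u$ is obtained by applying a fixed analytic function to $p$.

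The face polygons have the same transports for $\rho$ and $\rho^\sharp$, so they contribute equally. On a vertex polygon all transports are unitary. There the $\xi_k$ are skew-Hermitian, so \eqref{eq:cup} is real.

It remains to show that rectangles contribute zero. For a rectangle, \eqref{eq:cup} is $\pm\frac12\tr(\xi\wedge\xi')$, where
\[
\xi=(pu)^{-1}d(pu),\qquad \xi'=u^{-1}du-p^{-1}dp .
\]
This is pulled back from a $2$-form on the space of positive definite matrices $p$, so by continuity we may assume that $p$ has simple spectrum. In an eigenbasis, the differential of any function $T$ of $p$ is a diagonal matrix plus $[Y,T]$, with the same matrix of $1$-forms $Y$ for all $T$. The diagonal entries $\xi_{aa},\xi'_{aa}$ are multiples of the differential of the eigenvalue $p_a$, so their wedge product vanishes. For $a\ne b$, put $x=p_b/p_a$ and $y=u_b/u_a$. Then
\[
\xi_{ab}\wedge\xi'_{ba}=(xy-1)\Big(\frac1y-\frac1x\Big)Y_{ab}\wedge Y_{ba}=\Big(x+\frac1x-y-\frac1y\Big)Y_{ab}\wedge Y_{ba}.
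\]
The coefficient is symmetric in $a$ and $b$, so these terms cancel in pairs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:symp}]
The map is well defined and real analytic by Theorem \ref{thm:exist} and Propositions \ref{prop:nonzero} and \ref{prop:dual}. Its inverse is the same map for the opposite orientation. Its graph is semialgebraic by Proposition \ref{prop:lmi}, since $\rho^\sharp$ is a rational function of $(\rho,K)$. It preserves $\Im\omega_G$ by Proposition \ref{prop:forms}.
\end{proof}

\section{Convergence to Hitchin's equations}\label{sec:conv}

We treat both parts of Theorem \ref{thm:conv} together. The idea is to test the inequalities $Q_i(K)\ge0$ on polygons built from the smooth solution.

Regard $H$ as an equivariant matrix function on the universal cover, where $\nabla=d$. Put
\[
\eta=H^{-1}dH,\qquad c=\tan(\theta/2),\qquad \nabla^\sharp=d+\ii c\,{*\eta}=d+c\,(\eta^{1,0}-\eta^{0,1}).
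\]
In case (a) we have $\eta=-(\lambda+\lambda^{-1})(\Psi+\Psi^\dagger)$ and $c=(1-\lambda^2)/(1+\lambda^2)$, so $\nabla^\sharp=\nabla_{1/\lambda}$. In case (b) we have $c=1$ and $\Psi=-\eta^{1,0}$, so $\nabla^\sharp=D+\Psi^\dagger$, the $H$-dual of $\nabla$. In both cases $\nabla^\sharp$ is flat.

All estimates below take place on a fixed connected finite union of unit squares in the universal cover. It contains a neighborhood of a fundamental domain and of its translates by a set of generators. Constants do not depend on $N$.

Fix $\beta\in(0,1)$ such that every cone angle of $M$ is at most $2\pi/\beta$. Since $H$ is smooth in conformal coordinates, its derivatives of order $m=1,2,3$ in flat coordinates are $O(r^{\beta-m})$, where $r$ is the distance to the corners of the unit squares. Put $h=1/N$ and, for a vertex $i$ at distance $r_i$ from these corners,
\[
\delta_i=h\,r_i^{\beta-1},\qquad \varepsilon_i=h^3r_i^{\beta-3}.
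\]
Comparing sums with integrals gives
\begin{equation}\label{eq:sums}
\max\delta_i=O(h^\beta),\qquad \sum\delta_i^2=O(1),\qquad \sum\varepsilon_i=O(h^\beta).
\end{equation}
Also $\delta_i^2\le h^2r_i^{\beta-2}=O(\sqrt{\varepsilon_i})$. Let $H_i$ be the value of $H$ at the vertex $i$. In this section $\varphi_{ij}$, $U_k$ and $R^H_{ij}$ are computed from the family $(H_i)$.

\begin{lemma}\label{lem:consistent}
Up to $O(\varepsilon_i)$, the matrix $R^H_{ij}$ is the parallel transport of $\nabla^\sharp$ along the common side of the small squares $i$ and $j$, from right to left. Consequently $U_4=e^{4\ii\theta}I+O(\varepsilon_i)$ at the vertex $i$.
\end{lemma}

\begin{proof}
If $r_i\le10h$, both matrices are $I+O(h^\beta)$, and $\varepsilon_i$ is comparable to $h^\beta$. Otherwise let $\tau$ be the unit vector from $i$ to $j$ at the midpoint of the side, and let $s=H_i^{-1}H_j$. Expanding about the midpoint gives $\log s=h\eta(\tau)+O(\varepsilon_i)$. The quantity $2\varphi_{ij}-\theta$ is an odd function of $\log s$ with derivative $-c$ at $0$. So
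\[
R^H_{ij}=\exp(-\ii ch\,\eta(\tau))+O(\varepsilon_i).
\]
The side has direction $\ii\tau$, and $(*\eta)(\ii\tau)=\eta(\tau)$. So the midpoint rule gives the same expression for the transport. The last claim follows from the flatness of $\nabla^\sharp$.
\end{proof}

Now let $K$ be \emph{any} nonzero element of $\cone(\rho)$. Put $T_i=H_i^{-1}K_i$, and scale $K$ so that the largest eigenvalue occurring among the $T_i$ is $1$. In particular $K$ is bounded.

\begin{lemma}\label{lem:test}
There are numbers $b_i\ge\sqrt{\varepsilon_i}$ with $\sum b_i^2=O(h^\beta)$ such that, for every vertex $i$ with neighbors $1,\dots,4$ and every polygon $w$,
\[
\sum_{k=1}^4(\Delta_kw)^*B_k=O(b_i|w|),\qquad\text{where}\quad B_k=(K_k-T_i^*H_k)(U_k-U_{k-1}).
\]
\end{lemma}

\begin{proof}
For $a\in\C^n$ let $v^a=(a,U_1a,U_2a,U_3a,e^{4\ii\theta}a)$. Put $e_i=\sum_aQ_i(K)(v^a)\ge0$, where $a$ runs over an $H_i$-orthonormal basis. By Lemma \ref{lem:consistent}, replacing the last point of $v^a$ by $U_4a$ changes $e_i$ by $O(\varepsilon_i)$. After this replacement, the contribution of the edge $ij$ is a trace, which can be computed in any $H_i$-orthonormal basis.

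Choose an eigenbasis of $H_i^{-1}H_j$. By \eqref{eq:kite}, an eigenvector $a$ with eigenvalue $s$ and angle $\varphi$ contributes
\[
\frac{4\sin^2\varphi}{\sin\theta}\,a^*(K_j-sK_i)a .
\]
At the other end of the edge, the $H_j$-unit vector $a/\sqrt s$ contributes
\[
\frac{4\sin^2(\theta-\varphi)}{s\sin\theta}\,a^*(K_i-s^{-1}K_j)a .
\]
These cancel, since $\sin(\theta-\varphi)=s\sin\varphi$. Hence $\sum_{i\in V}e_i=O(h^\beta)$. Set $b_i=\sqrt{e_i+\varepsilon_i}$.

The form $Q_i(K)$ is nonnegative and bounded, so the Cauchy--Schwarz inequality gives $Q_i(K)(w,v^a)=O(b_i|w|)$. By \eqref{eq:telescope} and Lemma \ref{lem:consistent}, $Q_i(H)(T_iw,v^a)=O(\varepsilon_i|w|)$. Since $K_i=T_i^*H_i$, the difference of these two expressions is
\[
\frac1{\sin\theta}\sum_k(\Delta_kw)^*(K_k-T_i^*H_k)\Delta_kv^a.
\]
As $\Delta_kv^a=(U_k-U_{k-1})a+O(\varepsilon_i)$, the claim follows.
\end{proof}

\begin{proposition}\label{prop:conv}
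Uniformly over all such $K$,
\[
\max_i\|T_i-I\|=O\big(N^{-\beta/2}\sqrt{\log N}\big),\qquad \sum_{ij}\|T_j-T_i\|^2\to0 .
\]
\end{proposition}

\begin{proof}
We have $U_k-U_{k-1}=e^{\ii(k-1)\theta}(e^{\ii\theta}-1)I+O(\delta_i)$.

In case (a), the sides of $w$ are arbitrary, so $B_k=O(b_i)$. Since $K_k-T_i^*H_k=(T_k-T_i)^*H_k$, we obtain $T_k-T_i=O(b_i)$ for large $N$.

In case (b), the sides of $w$ sum to zero, and we only get $B_{k+1}-B_k=O(b_i)$. By the Narasimhan--Seshadri theorem \cite{NS}, $H=A^*A$, where $A$ is holomorphic and invertible, and $A(\gamma x)\rho_\gamma=u_\gamma A(x)$ for an irreducible unitary representation $u$. The derivatives of $A$ obey the same bounds as those of $H$. Write $K_j=A_j^*C_jA_j$. Then $0\le C_j\le I$, $T_j=A_j^{-1}C_jA_j$, and
\[
K_k-T_i^*H_k=A_k^*(C_k-C_i)A_k+(A_k^*C_i-T_i^*A_k^*)A_k .
\]

We claim that the contribution of the last term to $B_k$ is independent of $k$, up to $O(\sqrt{\varepsilon_i})$. The function $A(x)^*C_i-T_i^*A(x)^*$ is antiholomorphic and vanishes at the vertex $i$. If $r_i\le10h$, the whole contribution is therefore $O(h^\beta)$. Otherwise the $k$-th neighbor lies at $\ii^k\zeta$ in a flat coordinate centered at $i$, where $|\zeta|=h$. The linear Taylor term is then proportional to $\ii^{-k}$, while the leading term of $U_k-U_{k-1}$ is proportional to $\ii^k$. The remaining terms are $O(\delta_i^2+h^2r_i^{\beta-2})$. This proves the claim.

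The Hermitian matrices $Y_k=A_i^*(C_k-C_i)A_i$ thus satisfy
\[
\ii Y_{k+1}-Y_k=O\big(b_i+\delta_i\max_l\|Y_l\|\big),\qquad k=1,2,3.
\]
Separating Hermitian and skew-Hermitian parts gives $C_k-C_i=O(b_i)$ for large $N$.

Let $Z=T$ in case (a) and $Z=C$ in case (b). We have shown that $\sum_{ij}\|Z_j-Z_i\|^2=O(h^\beta)$. The effective resistance between any two vertices of an $N\times N$ grid is $O(\log N)$ \cite{CRRST}. So the oscillation of $Z$ is $O(h^{\beta/2}\sqrt{\log N})$. By equivariance, $Z_i$ commutes up to this error with the generators of the irreducible representation $\rho$, respectively $u$. By Schur's lemma it is a scalar matrix up to an error of the same order, and by our normalization the scalar can be taken to be $1$. This proves the first estimate, and the second in case (a). In case (b), the second follows from \eqref{eq:sums} and
\[
T_j-T_i=O\big(\|C_j-C_i\|+\delta_i\|C_i-I\|\big).\qedhere
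\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
By Proposition \ref{prop:conv}, $\rho$ is $\alpha$-stable for large $N$. So by Theorem \ref{thm:cone} a pattern $K$ exists and is unique up to scale. The proposition also shows that $H_i^{-1}K_i\to I$ uniformly.

It remains to treat the dual holonomy. We have
\[
K_i^{-1}K_j=T_i^{-1}(H_i^{-1}H_j)T_j=H_i^{-1}H_j+O\big(\|T_j-T_i\|+\delta_i\|T_i-I\|\big).
\]
Hence the connection $R$ of the pattern satisfies $\sum_{ij}\|R_{ij}-R^H_{ij}\|^2\to0$.

For an integer $m\in[N/4,N/3]$, draw in each unit square the four lines $x,y\in\{m/N,1-m/N\}$. They form a connected graph $\Gamma_m$ with $O(N)$ small sides. Its complementary regions are disks, and it carries generators of $\pi_1(S_g)$ of bounded length. The graphs $\Gamma_m$ have no small side in common. So for some $m$, the sum of $\|R_{ij}-R^H_{ij}\|^2$ over $\Gamma_m$ is $o(1/N)$, and the sum of $\|R_{ij}-R^H_{ij}\|$ is $o(1)$. By Lemma \ref{lem:consistent} and \eqref{eq:sums}, the transports of $R$ and of $\nabla^\sharp$ along these generators differ by $o(1)$.
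\end{proof}

\section{Elements of $P(\Theta)$ as obstructions}\label{sec:oper}

Let $\Theta:E\to(0,\pi)$ be a Delaunay angle structure on a triangulation, and let $\alpha=\Theta/2$. We show how an element of $P(\Theta)$ produces singular elements of $\cone(\rho)$.

An element of $P(\Theta)$ has a developing map $z:\hat V\to\C P^1$ \cite{Lam}. Its holonomy is that of a complex projective structure, so it lifts to an irreducible representation $\rho$ in $SL(2,\C)$ \cite{Gunning}. Choose equivariant lifts $\zeta_i\in\C^2$ of the points $z_i$, and put $\ell_{ij}=|\det(\zeta_i,\zeta_j)|$.

At a vertex $i$, choose a unimodular basis in which $\zeta_i=(1,0)$. For its $k$-th neighbor, $\zeta_k$ is then a multiple of $(w_k,1)$ by a scalar of modulus $\ell_{ik}$. The cross ratio of the edge $ik$ is $(w_k-w_{k-1})/(w_{k+1}-w_k)$, and its argument is $\Theta_{ik}$. Hence
\[
w_{k+1}-w_k=h_ke^{-\ii\psi_k},\qquad h_k>0,\qquad \psi_k-\psi_{k-1}=\Theta_{ik}.
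\]
So the $w_k$ are the vertices of a convex polygon. We denote its area by $\mathcal A_i$.

\begin{proposition}\label{prop:obstruct}
Suppose some $y:V\to\mathbb R_{>0}$ satisfies, for every $i$,
\[
\kappa_i:=\sum_j\frac{\sin\Theta_{ij}}{\ell_{ij}^2}\,y_j<2\mathcal A_i\,y_i .
\]
Then the rank one forms $K_i(v)=|\det(\zeta_i,v)|^2/y_i$ lie in $\cone(\rho)$, and there is no matrix circle pattern with holonomy $\rho$.
\end{proposition}

\begin{proof}
Write a polygon at $i$ as $v_k=(q_k,e^{\ii\psi_k}x_k)$, with $q$ and $x$ periodic. Let
\[
\mathfrak a(x)=\sum_k\frac{2\Re(\bar x_{k-1}x_k)-\cos\Theta_{ik}\,(|x_{k-1}|^2+|x_k|^2)}{2\sin\Theta_{ik}}.
\]
This is the Hermitian extension of the area of a polygon with exterior angles $\Theta_{ik}$, as a function of its support numbers. By \eqref{eq:min},
\[
Q_i(K)(v)=-\frac{2\,\mathfrak a(x)}{y_i}+\sum_k\frac{\ell_{ik}^2}{y_k\sin\Theta_{ik}}\big|\Delta_kq-w_k\Delta_k(e^{\ii\psi}x)\big|^2 .
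\]
Summation by parts gives $\sum_kw_k\Delta_k(e^{\ii\psi}x)=-\sum_kh_kx_k$. Hence the minimum of the last sum over $q$ is $|\sum h_kx_k|^2/\kappa_i$, and the minimizer is unique up to a constant.

Let $p$ be the vector of support numbers of the polygon $(w_k)$. Then $\mathfrak a(p)=\mathcal A_i$ and $\sum h_kx_k=2\mathfrak a(p,x)$. Decompose $x=tp+x^\perp$ with $\mathfrak a(p,x^\perp)=0$. We get
\[
\min_qQ_i(K)(v)=2\mathcal A_i\Big(\frac{2\mathcal A_i}{\kappa_i}-\frac1{y_i}\Big)|t|^2-\frac{2\,\mathfrak a(x^\perp)}{y_i}.
\]
By Minkowski's inequality for mixed areas \cite{Schneider}, $\mathfrak a(x^\perp)\le0$, with equality only on the two-dimensional space of translations. So $Q_i(K)\ge0$, and its kernel has dimension $3$. If a pattern existed, Lemmas \ref{lem:polygon}(b) and \ref{lem:rigid}(a) would give a kernel of dimension at least $4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:oper}]
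For $t<1$ apply Theorem \ref{thm:exist}. For $t=1$ consider the symmetric matrix $\mathcal M$ given by $(\mathcal My)_i=2\mathcal A_iy_i-\kappa_i$. Its off-diagonal entries are nonpositive and the graph is connected, so its lowest eigenvalue has a positive eigenvector $y$. By Proposition \ref{prop:obstruct}, it suffices to show that $y^T\mathcal My>0$.

A triangle $ijk$ contributes a side of length $\ell_{jk}/(\ell_{ij}\ell_{ik})$ to the polygon at $i$. So the product of its sides at $i$ and at $j$ is $\ell_{ij}^{-2}$. Let $h,h'$ be the sides at $i$, and $\tilde h,\tilde h'$ the sides at $j$, of the two triangles adjacent to $ij$. Then
\[
2y_iy_j\,\ell_{ij}^{-2}=2y_iy_j\sqrt{hh'\tilde h\tilde h'}\le hh'\,y_i^2+\tilde h\tilde h'\,y_j^2 .
\]
It is therefore enough to prove, at each vertex, that
\begin{equation}\label{eq:ears}
2\mathcal A_i>\sin\Theta\sum_kh_kh_{k+1}.
\end{equation}

Let $\theta_{kl}\in[0,\pi]$ be the angle between the directed sides $k$ and $l$. Average the formula $2\mathcal A_i=\sum_{k<l}h_kh_l\sin(\psi_l-\psi_k)$ over the $d$ choices of a first side. Then add a multiple of $\sum_{k,l}h_kh_l\cos\theta_{kl}$, which vanishes because the polygon is closed. This gives
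\[
4\mathcal A_i=\sum_{k,l}h_kh_l\,f(\theta_{kl}),\qquad f(x)=\Big(1-\frac x\pi\Big)\sin x+\frac{\Theta\tan\Theta}{\pi}\cos x .
\]
Since $f(0)=-f(\pi)>0$ and $d$ is even, the terms with $\theta_{kl}\in\{0,\pi\}$ add up to $\frac12f(0)\sum_k(h_k-h_{k+d/2})^2\ge0$. Moreover $f(\Theta)=\sin\Theta$, $f(\pi-\Theta)=0$, and $f>0$ on $[2\Theta,\pi-2\Theta]$. As $d\ge8$, the value $\theta_{kl}=2\Theta$ lies in this interval. This proves \eqref{eq:ears}.
\end{proof}

Triangulations as in Theorem \ref{thm:oper} exist in every genus $g>1$. For $d=8$, take the Bolza surface tiled by sixteen equilateral triangles, and its covers.

\begin{thebibliography}{99}

\bibitem{BS04} A.~I. Bobenko and B.~A. Springborn, \emph{Variational principles for circle patterns and Koebe's theorem}, Trans. Amer. Math. Soc. \textbf{356} (2004).

\bibitem{BS02} A.~I. Bobenko and Yu.~B. Suris, \emph{Integrable non-commutative equations on quad-graphs. The consistency approach}, Lett. Math. Phys. \textbf{61} (2002).

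\bibitem{BW} F. Bonsante and M. Wolf, \emph{Projective rigidity of circle packings}, arXiv:2307.08972.

\bibitem{CRRST} A.~K. Chandra, P. Raghavan, W.~L. Ruzzo, R. Smolensky and P. Tiwari, \emph{The electrical resistance of a graph captures its commute and cover times}, Comput. Complexity \textbf{6} (1996).

\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Un principe variationnel pour les empilements de cercles}, Invent. Math. \textbf{104} (1991).

\bibitem{Corlette} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. \textbf{28} (1988).

\bibitem{Don87} S.~K. Donaldson, \emph{Twisted harmonic maps and the self-duality equations}, Proc. London Math. Soc. \textbf{55} (1987).

\bibitem{Don92} S.~K. Donaldson, \emph{Boundary value problems for Yang--Mills fields}, J. Geom. Phys. \textbf{8} (1992).

\bibitem{GLM} J. Gaster, B. Loustau and L. Monsaingeon, \emph{Computing harmonic maps between Riemannian manifolds}, Canad. J. Math. \textbf{75} (2023).

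\bibitem{Goldman} W.~M. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. \textbf{54} (1984).

\bibitem{Gunning} R.~C. Gunning, \emph{Special coordinate coverings of Riemann surfaces}, Math. Ann. \textbf{170} (1967).

\bibitem{Hitchin} N.~J. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. \textbf{55} (1987).

\bibitem{KMT} S. Kojima, S. Mizushima and S.~P. Tan, \emph{Circle packings on surfaces with projective structures}, J. Differential Geom. \textbf{63} (2003).

\bibitem{Lam} W.~Y. Lam, \emph{Pullback of symplectic forms to the space of circle patterns}, arXiv:2404.17458.

\bibitem{LamTori} W.~Y. Lam, \emph{Space of circle patterns on tori and its symplectic form}, arXiv:2406.06733.

\bibitem{LX} S. Li and X. Xiang, \emph{Projective circle packings in a prescribed conformal class}, arXiv:2612.20434.

\bibitem{Mochizuki} T. Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles II}, Geom. Topol. \textbf{13} (2009).

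\bibitem{NS} M.~S. Narasimhan and C.~S. Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. \textbf{82} (1965).

\bibitem{RBC} A.~S. Rapinchuk, V.~V. Benyash-Krivetz and V.~I. Chernousov, \emph{Representation varieties of the fundamental groups of compact orientable surfaces}, Israel J. Math. \textbf{93} (1996).

\bibitem{Rivin} I. Rivin, \emph{Euclidean structures on simplicial surfaces and hyperbolic volume}, Ann. of Math. \textbf{139} (1994).

\bibitem{RS} B. Rodin and D. Sullivan, \emph{The convergence of circle packings to the Riemann mapping}, J. Differential Geom. \textbf{26} (1987).

\bibitem{Schlenker} J.-M. Schlenker, \emph{Projective rigidity of circle patterns and polyhedral surfaces in hyperbolic ends}, arXiv:2508.15339.

\bibitem{Schneider} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

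\bibitem{Schramm} O. Schramm, \emph{Circle patterns with the combinatorics of the square grid}, Duke Math. J. \textbf{86} (1997).

\bibitem{Simpson} C.~T. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem{Ward} R.~S. Ward, \emph{Symmetric instantons and discrete Hitchin equations}, arXiv:1509.09128.

\end{thebibliography}

\end{document}
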